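# The sharp exponent in the many-body adiabatic theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** A quantum spin system in $\mathbb Z^d$ is driven in time $T$ along a path of finite-range Hamiltonians with a unique gapped ground state. For driving of Gevrey class $\sigma$, we prove that the final error in local observables is at most $C\exp(-T^a)$ for every $a<\min(1/2,1/\sigma)$, uniformly in the volume. We also prove that a gapped ground state, once dressed, survives a local perturbation of strength $\varepsilon$ for a time $\exp(\varepsilon^{-a})$ for every $a<1/2$. Both exponents are optimal in every dimension $d\ge2$. The adiabatic exponent had been predicted to be $1/d$, and the lifetime was known for $a<1/(2d-1)$.

## 1. Introduction

### Setting

Let $\Lambda\subset\mathbb Z^d$ be finite, with a finite-dimensional Hilbert space at each site. Write $B(x,r)$ for sup-norm balls in $\Lambda$ and $\langle A\rangle_\psi=\langle\psi,A\psi\rangle$. An *$(r_0,J)$-Hamiltonian* is a sum $\sum_xh_x$ of self-adjoint terms, with $h_x$ supported in $B(x,r_0)$ and $\|h_x\|\le J$. It is *gapped* if its lowest eigenvalue is simple and lies at least $1$ below the rest of the spectrum.

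For $\sigma>1$, a *$\sigma$-protocol* is a pair of $(r_0,J)$-Hamiltonians $H(s)=\sum h_x(s)$ and $V(s)=\sum v_x(s)$, $s\in\mathbb R$, such that:

- $H(s)$ is gapped, with ground state $\Omega(s)$;
- $h_x'=v_x=0$ outside $(0,1)$;
- $\|h_x^{(k)}\|,\|v_x^{(k)}\|\le J^{k+1}k!^\sigma$ for all $k\ge0$.

We study
$$i\psi'=(TH(s)+V(s))\psi,\qquad\psi(0)=\Omega(0).\tag{1}$$
The usual adiabatic problem is $V=0$. We do not assume that $H+V/T$ has a gap.

### Previous results

For a system of fixed size, the error at $s=1$ is $O(\exp(-cT^{1/\sigma}))$ (Nenciu [N]). The constants deteriorate with the volume.

Bachmann, De Roeck and Fraas [BDF1, BDF2] proved a volume-independent error $O(T^{-\infty})$ for local observables. Teufel [T] allowed gap-closing perturbations. From a heuristic optimal truncation, [BDF1] predicted a dimension-dependent error $\exp(-cT^{1/d})$; see also [BDF3, §4]. Optimal truncation in extended systems is studied by Maier [M]. Yu, Chen and Lin [YCL, Appendix C] prove Gevrey-2 leakage bounds, which give polylogarithmic preparation times with a dimension-dependent power.

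For a static perturbation of strength $\varepsilon$ of a general gapped Hamiltonian, Yin and Lucas [YL] proved a lifetime $\exp(\varepsilon^{-a})$ for $a<1/(2d-1)$. They remarked that this is likely not tight for $d>1$. Longer lifetimes are known under extra structure, such as commuting terms with integer spectrum [ADHH] or Ising-type false vacua [YSL].

### New results

**Theorem 1.** Let $0<a<\min(1/2,1/\sigma)$. There is $C=C(d,r_0,J,\sigma,a)$ such that, for every $\sigma$-protocol, every $T\ge1$ and every $A$ supported in a ball of radius $T$,
$$|\langle A\rangle_{\psi(1)}-\langle A\rangle_{\Omega(1)}|\le C\|A\|e^{-T^a}.$$

Summing over the terms of $H(1)$ and using the gap gives
$$1-|\langle\Omega(1),\psi(1)\rangle|^2\le C|\Lambda|e^{-T^a}.$$
Thus a Gevrey-2 schedule reaches infidelity $\delta$ in time $\log^{2+o(1)}(|\Lambda|/\delta)$ in every dimension.

We use the ramp
$$\varrho(\theta)=\frac{e^{-1/\theta}}{e^{-1/\theta}+e^{-1/(1-\theta)}}\qquad(0<\theta<1),$$
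extended by $0$ and $1$. It is of Gevrey class 2 [GMO, Appendix B]. Let $H_0,V$ be time-independent $(r_0,J)$-Hamiltonians, with $H_0$ gapped and with ground state $\Omega$. For $T=1/\varepsilon\ge3$, the *switched state* $\Phi$ is the value at $s=1/3$ of the solution of
$$i\psi'=(TH_0+\varrho(3s)V)\psi,\qquad\psi(0)=\Omega.$$

**Theorem 2.** Let $0<a<1/2$ and $\Phi_t=e^{-it(H_0+\varepsilon V)}\Phi$. If $\|A\|\le1$ and $A$ is supported in a ball of radius $r$, then for all $t$
$$|\langle A\rangle_\Phi-\langle A\rangle_\Omega|\le C\varepsilon,\qquad|\langle A\rangle_{\Phi_t}-\langle A\rangle_\Phi|\le C(1+|t|)^{1+d/2}e^{-\varepsilon^{-a}},$$
where $C=C(d,r_0,J,a,r)$.

**Theorem 3.** Let $d\ge2$ and $\sigma>1$, and put $t_*=\exp(\sqrt T\log^8T)$. There is $J=J(\sigma)$ such that, for every large $T$, the following exist with $r_0=1$ and local dimension $4$.

(a) A gapped $H_0$, a perturbation $V$ and a one-site projection $O$ with this property. For every unit vector $\Phi$ within distance $1/40$ of the ground state of $H_0$, evolution under $H_0+V/T$ changes $\langle O\rangle_\Phi$ by at least $1/6$ at some time $t\le t_*$. Up to a phase, the switched state is such a vector.

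(b) A $\sigma$-protocol with $V=0$, and an observable $A$ of norm at most $1$ supported in a ball of radius $1$, such that $|\langle A\rangle_{\psi(1)}-\langle A\rangle_{\Omega(1)}|\ge1/t_*$.

A single spin already forces $a\le1/\sigma$. With Pauli matrices $\mathsf X,\mathsf Y,\mathsf Z$ and a Gevrey-$\sigma$ bump $\chi$ supported in $[0,1]$, take
$$H(s)=\tfrac12\mathsf Z+e^{-T^{1/\sigma}}\chi(s)(\mathsf X\cos Ts+\mathsf Y\sin Ts).$$
This is a $\sigma$-protocol uniformly in $T$, and its transition probability is $\sin^2(Te^{-T^{1/\sigma}}\int\chi)$.

Hence, **for every $d\ge2$, the optimal adiabatic exponent is $\min(1/2,1/\sigma)$ and the optimal lifetime exponent is $1/2$.** The one-body law fails for $d\ge2$, as [BDF1] expected, but the exponent does not decrease further with $d$.

Optimality refers to bounds that are uniform over the stated class. The examples depend on $T$ and are not translation invariant. Unlike [BDF2, YL], we require finite range and a nondegenerate ground state. For $d=1$, the lifetime in [YL] is longer than ours.

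### Method

The starting point is the analysis of *optimal balance* by Gottwald, Mohamad and Oliver [GMO]. There a slow state is produced by a Gevrey ramp that is flat at both ends. It is compared with an optimally truncated expansion whose ramp-dependent terms vanish at the ends, and it is tested by evolving and rebalancing. We use this scheme in Sections 3 and 6.

Applying the scheme to local operators costs a dimension-dependent factor at each order. We therefore run the local expansion only to a fixed order. We then rotate by an operator $\mathcal N$ that counts excitations. In the rotated frame the Hamiltonian dominates $\mathcal N/T$, while its second derivative is essentially dominated by $\mathcal N$. A Glaeser-type inequality [G] bounds the first derivative by about $\sqrt T$ times the Hamiltonian. This square root gives the exponent $1/2$.

## 2. Locality

Constants never depend on $\Lambda$, on $T$, or on the protocol within its class. For $X\subset\Lambda$, let $\mathbb E_X$ be the normalized partial trace over $X$, that is, the Haar average of conjugations by unitaries on $X$. Set
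$$\Delta_X=\mathrm{id}-\mathbb E_X,\qquad\operatorname{tail}_{x,r}(b)=\|\Delta_{\Lambda\setminus B(x,r)}b\|,\qquad|K|_*=\max_y\|\Delta_{\{y\}}K\|.$$
Telescoping gives $\|\Delta_XK\|\le|X||K|_*$. Also $\|\Delta_Xb\|\le2\|\Delta_Yb\|$ for $X\subset Y$. Decomposing $b$ into shells gives
$$\|[K,b]\|\le C|K|_*\Big(r^d\|b\|+\sum_{l\ge\lfloor r\rfloor}l^d\operatorname{tail}_{x,l}(b)\Big)\qquad(r\ge1).\tag{2}$$
The first term is absent if $K$ acts trivially on $B(x,r)$.

We use the Lieb–Robinson bound [LR, NSY] in the following form. Let $\alpha$ be the Heisenberg evolution of a time-dependent $(R,J')$-Hamiltonian over a time $t$, and let $b$ be supported in $B(x,r)$, with $r,R\ge1$. Then
$$\operatorname{tail}_{x,r+l}(\alpha(b))\le C_dr^d\|b\|\exp\big(C_dJ'R^dt-l/(2R)\big).\tag{3}$$

A family $(b_x(s))$ is *almost local* if
$$\|b_x^{(k)}\|+r^j\operatorname{tail}_{x,r}(b_x^{(k)})\le C_{j,k}\qquad\text{for all }j,k\ge0,$$
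uniformly in $x$, $s$ and $r\ge1$. Let $\mathcal S$ be the class of sums $\sum_xb_x$ of self-adjoint almost local families. Elements of $\mathcal S$ satisfy $|K^{(k)}|_*\le C_k$. The *flow of $Z$* is the solution of $iU'=ZU$, $U(-2)=1$. Generators of flows will always vanish outside $[-2,3]$.

The following closure properties are standard; compare [BDF2, NSY].

**Lemma 4.** Let $(b_x)$ be almost local and $K\in\mathcal S$.

(a) The family $([K,b_x])$ is almost local.

(b) If $\alpha$ is generated by $K$, traversed at any speed, over a time $t$, then $\operatorname{tail}_{x,r}(\alpha(b_x))=O(r^{-\infty})$ uniformly for $r\ge1+t^2$.

(c) The family $(e^{itK(s)}b_x(s)e^{-itK(s)})$ is almost local, with constants polynomial in $t$.

(d) If $Y$ is the flow of an element of $T^{-p}\mathcal S$, $p\ge0$, then $(T^p(Y^*b_xY-b_x))$ is almost local.

*Proof.* Write $K=\sum k_y$. For (a), $\|[k_y,b_x]\|=O(|x-y|^{-\infty})$, and the terms with $|x-y|\le r/2$ have tails $O(r^{-\infty})$ outside $B(x,r)$.

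For (b), truncate $b_x$ and all $k_y$ to radius $R=r^{1/(4d+4)}$. By (3), the truncated evolution has rapidly decreasing tails from radius $r$ on. The discarded part of $K$ has $|\cdot|_*=O(R^{-\infty})$. By Duhamel's formula and (2), it contributes $tr^dO(R^{-\infty})=O(r^{-\infty})$.

For (c), part (b) gives $C_{j,0}\le C_j(1+t^2)^j$. Derivatives in $s$ follow inductively from Duhamel's formula and (a).

For (d), apply (a) and (b) to $Y(s)^*bY(s)-b=i\int_{-2}^sY^*[Z,b]Y\,du$, where $Z$ generates $Y$. ∎

Consequently, products and inverses of flows of elements of $\mathcal S$ are again such flows. So is $e^{iX(s)}$, if $X\in\mathcal S$ vanishes for $s\le-2$ and is constant for $s\ge3$.

## 3. An adiabatic lemma with form bounds

**Lemma 5.** Let $K(s)$ be a smooth family of Hermitian matrices, constant for $s\le-2$ and for $s\ge3$. Suppose $K(s)$ has one simple eigenvalue in $[-\frac14,\frac14]$, with projection $P(s)$, and all others in $[\frac34,\infty)$.

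(a) If $K''\le\mu^2(K+2)$ everywhere, then $\pm K'\le\mu(K+2)$.

(b) Suppose $\pm K^{(k)}\le k!\,\nu^k(K+2)$ for $1\le k\le n$. Then the propagator $U$ of $i\psi'=TK\psi$ from $-2$ to $3$ satisfies
$$\|UP(-2)U^*-P(3)\|\le5T(Cn\nu/T)^n,$$
with an absolute constant $C$.

*Proof.* (a) Fix a unit vector $\xi$. Put $f=\langle K+2\rangle_\xi>0$ and $u=f'/f$. The function $u$ has compact support. At its extrema $0=u'=f''/f-u^2$, so $u^2\le\mu^2$.

(b) Let $E$ be the simple eigenvalue and $R=(K-E)^{-1}(1-P)$ the reduced resolvent. Define $P_0=P$ and
$$P_j=i(RP_{j-1}'P-PP_{j-1}'R)+S_j-2PS_jP,\qquad S_j=\sum_{l=1}^{j-1}P_lP_{j-l}.$$
This is Nenciu's recursion, and it satisfies $[K,P_j]=iP_{j-1}'$ [N]. Thus $\Pi=\sum_{j<n}T^{-j}P_j$ obeys $i\Pi'-T[K,\Pi]=iT^{1-n}P_{n-1}'$. At both ends all derivatives of $K$ vanish, so $\Pi=P$ there. It remains to show $\|P_{n-1}'(s_0)\|\le(Cn\nu)^n$ for every $s_0$.

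This quantity depends only on the $n$-jet of $K$ at $s_0$. We may therefore replace $K$ by its Taylor polynomial $K(z)$ of degree $n$. Put $D=K(s_0)+2$. For $|z-s_0|\le1/(100\nu)$ and $|\zeta|=1/2$,
$$\|D^{-1/2}(K(z)-K(s_0))D^{-1/2}\|\le\tfrac1{99},\qquad\|D^{1/2}(K(s_0)-\zeta)^{-1}D^{1/2}\|\le11.$$
A Neumann series bounds $(K(z)-\zeta)^{-1}$ by an absolute constant. Hence $P(z)$, $(\zeta-E(z))^{-1}$ and
$$R(z)=\frac1{2\pi i}\oint_{|\zeta|=1/2}(K(z)-\zeta)^{-1}(\zeta-E(z))^{-1}\,d\zeta$$
are holomorphic and bounded by absolute constants on this disc.

Let $\delta=1/(100n\nu)$. By Cauchy's estimate and induction, $\|P_j\|\le c_j\delta^{-j}$ on the disc of radius $(n-j)\delta$, where
$$c_j=C\Big(c_{j-1}+\sum_{l=1}^{j-1}c_lc_{j-l}\Big).$$
As in [GMO, §5], this majorant grows at most exponentially: $y=\sum_{j\ge1}c_jx^j$ solves $y=C(c_0x+xy+y^2)$, so it is analytic near $0$. One more Cauchy estimate gives $\|P_{n-1}'(s_0)\|\le c_{n-1}\delta^{-n}$. ∎

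## 4. A frame in which the Hamiltonian controls its derivatives

Write $K_0=H+V/T$, $\Omega=\Omega(0)$ and $Q=1-|\Omega\rangle\langle\Omega|$. Substituting $\psi=U\tilde\psi$ in $i\psi'=TK\psi$ replaces $K$ by
$$K^U=U^*KU-iT^{-1}U^*U'.$$
If $U$ is the flow of $Z$, then $K^U=U^*(K-Z/T)U$. Fix an integer $p\ge1$. The symbol $\equiv$ means equality modulo $T^{-p}\mathcal S$ and multiples of the identity.

### The expansion to fixed order

The next lemma is a version of the expansions in [BDF2, T]. It uses the spectral flow of [HW, BMNS].

**Lemma 6.** There are flows $U_0$ and $U_1$ of elements of $\mathcal S$ and $T^{-1}\mathcal S$, respectively, and self-adjoint almost local families $e_x,f_x$, such that
$$K_0^{U_0U_1}\equiv\sum_x(e_x+T^{-1}f_x),\qquad e_x\Omega=f_x\Omega=0,\qquad\sum_xe_x\ge Q.$$
Moreover $U_0(s)\Omega\propto\Omega(s)$. Outside $[0,1]$ we have $U_0'=0$, $U_1=1$ and $e_x'=f_x=0$.

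*Proof.* Choose a real even Schwartz function $w$ with $\int w=1$ and Fourier transform supported in $(-1,1)$. For gapped $K\in\mathcal S$ put
$$\mathcal F_K(b)=\int w(t)e^{itK}be^{-itK}dt,\qquad\mathcal I_K(b)=\int w(t)\int_0^te^{iuK}be^{-iuK}du\,dt.$$
Both maps preserve almost locality, by Lemma 4(c). We have $b+i[K,\mathcal I_K(b)]=\mathcal F_K(b)$, and the ground state of $K$ is an eigenvector of $\mathcal F_K(b)$.

Let $U_0$ be the flow of $-\mathcal I_H(H')$, and let $\tilde H=U_0^*HU_0$. Then $\tilde H'=U_0^*\mathcal F_H(H')U_0$ has the ground state of $\tilde H$ as an eigenvector. By first-order perturbation theory, the ground-state projection of $\tilde H$ is constant. Let $e_x$ be $U_0^*\mathcal F_H(h_x)U_0$ minus its expectation in $\Omega$. Then $e_x\Omega=0$ and $\sum e_x=\tilde H-\langle\tilde H\rangle_\Omega\ge Q$.

Suppose the generator has been brought to the form $\tilde H+T^{-1}\sum f_x+T^{-j}R_j$, up to a scalar. Here $f_x\Omega=0$, $R_j\in\mathcal S$, and $f_x,R_j$ vanish outside $[0,1]$. The generator $K_0^{U_0}$ has this form with $j=1$ and $f_x=0$.

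Transform by $\exp(iT^{-j}\mathcal I_{\tilde H}(R_j))$. By Taylor's formula and Lemma 4, this replaces $T^{-j}R_j$ by $T^{-j}\mathcal F_{\tilde H}(R_j)+T^{-j-1}R_{j+1}$ with $R_{j+1}\in\mathcal S$. Each local term of $\mathcal F_{\tilde H}(R_j)$ has $\Omega$ as an eigenvector. Subtract the eigenvalues and absorb these terms into the $f_x$. Stop at $j=p$, and let $U_1$ be the product of the exponentials. ∎

The evolution generated by $T\sum(e_x+f_x/T)$ fixes $\Omega$. By Duhamel's formula, Lemma 4(b) and (2), the remainder changes almost local expectations by $O(T^{1-p+2d})$. Taking $p=2d+2$ and applying Lemma 4(d) to $U_1$, we recover the known bound
$$|\langle A\rangle_{\psi(s)}-\langle A\rangle_{\Omega(s)}|\le C_r\|A\|/T\qquad(0\le s\le1)\tag{4}$$
for $A$ supported in a ball of radius $r$.

### Rotation by a counting operator

Fix $\eta>0$ and an integer $k_0\ge2$, and put $\kappa=T^\eta$. With $|b|=(b^*b)^{1/2}$, define the $s$-independent operators
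$$n_x=\sum_{c\in\{e,f\}}\sum_{k=0}^{k_0}\Big(|c_x^{(k)}(0)|+\int_0^1|c_x^{(k+1)}|\,ds\Big),\qquad\mathcal N=\sum_xn_x.$$
Then $n_x\ge0$ and $n_x\Omega=0$. For all $s$ and $k\le k_0$ we have $\pm e_x^{(k)}\le n_x$ and $\pm f_x^{(k)}\le n_x$. The family $(n_x)$ is almost local, because $\||b|-|c|\|\le\|b^2-c^2\|^{1/2}$ for self-adjoint $b,c$.

Let $\chi(s)=\varrho(s+1)\varrho(2-s)$. It equals $1$ on $[0,1]$ and is supported in $[-1,2]$. Put $\phi(s)=2\int_{-\infty}^s\chi$ and
$$\mathcal V=U_0U_1e^{i\phi\mathcal N},\qquad g_x=e^{-i\phi\mathcal N}\big(e_x+T^{-1}(f_x+2\chi n_x)\big)e^{i\phi\mathcal N}.$$
Then $\mathcal V$ is the flow of some $Z^\circ=\sum z_x^\circ\in\mathcal S$ whose terms vanish outside $[-1,2]$. The family $(g_x)$ is almost local, and $g_x'=0$ outside $[-1,2]$. Since $\sum f_x\ge-\chi\mathcal N$,
$$K_0^{\mathcal V}\equiv\sum_xg_x,\qquad g_x\Omega=0,\qquad\sum_xg_x\ge Q+T^{-1}\chi\mathcal N.\tag{5}$$

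**Lemma 7.** For large $T$, every $X\subset\Lambda$ with $|X|\le T^{4d}$, and $1\le k\le k_0$,
$$\pm\sum_{x\in X}g_x^{(k)}\le\kappa\chi\mathcal N+1.$$

*Proof.* Conjugation by $e^{i\phi\mathcal N}$ fixes the right side. After removing it, $g_x^{(k)}$ becomes
$$(\partial_s-2i\chi\operatorname{ad}_{\mathcal N})^k\big(e_x+T^{-1}(f_x+2\chi n_x)\big).$$
This is a sum of boundedly many terms $\beta(s)(i\operatorname{ad}_{\mathcal N})^jc_x(s)$ with
$$j\le k,\qquad\pm c_x\le n_x,\qquad|\beta|\le C\sum_{l=0}^k|\chi^{(l)}|.$$
Indeed, the only terms without a factor $\chi^{(l)}$ are $e_x^{(k)}$ and $f_x^{(k)}/T$. They vanish outside $[0,1]$, so they can be multiplied by $\chi$.

Let $\ell=\kappa^{1/(3d(k_0+1))}$ and $N_x=\sum_{y\in B(x,\ell)}n_y$. Replace $\mathcal N$ by $N_x$ in one commutator at a time, starting with the outermost. By Lemma 4(a), the total error is $O(\ell^{-\infty})=O(T^{-\infty})$.

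Since $\pm c_x\le N_x$, we can write $c_x=N_x^{1/2}uN_x^{1/2}$ with $u=u^*$ and $\|u\|\le1$. Therefore
$$\pm(i\operatorname{ad}_{N_x})^jc_x=\pm N_x^{1/2}\big((i\operatorname{ad}_{N_x})^ju\big)N_x^{1/2}\le(2\|N_x\|)^jN_x.$$
Summing over $x$ gives
$$\pm\sum_{x\in X}(i\operatorname{ad}_{\mathcal N})^jc_x\le C\kappa^{1/3}\mathcal N+O(T^{-\infty}).\tag{6}$$

The ramp satisfies $|\varrho^{(l)}(\theta)|\le C_l\theta^{-2l}\varrho(\theta)$ and $\varrho(\theta)\le Ce^{-1/\theta}$ on $(0,1]$. Splitting at $\theta=\kappa^{-1/(6k_0)}$ shows that, at each $s$, either $|\beta|\le C\kappa^{1/3}\chi$ or $|\beta|=O(T^{-\infty})$. In the first case use (6). In the second, use that the left side of (6) has norm at most $C|X|$. ∎

## 5. Proof of Theorem 1

A $\sigma$-protocol with $\sigma<2$ is also a $2$-protocol, so assume $\sigma\ge2$. We may take $T$ large, $A=A^*$, $\|A\|\le1$, and $A$ supported in $B(x_0,T)$. Choose
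$$p=3d+1,\qquad\eta=\frac{1/\sigma-a}{2d+2},\qquad k_0=\lceil2p/\eta\rceil.$$
Then $\kappa^{d+1}\le T^{1/4}$.

### Step 1. A Gevrey frame

Take a real Gevrey-2 function $\zeta$ supported in $[-1,1]$, with integral $1$ and vanishing moments of orders $1,\dots,k_0$. A bump times a suitable polynomial will do. A bar denotes convolution in $s$ with $\kappa\zeta(\kappa\,\cdot)$. If $(b_x)$ is almost local, then so is $(T^p(\bar b_x-b_x))$, by Taylor's formula. Also
$$\|\bar b_x^{(k)}\|\le C(C\kappa)^kk!^2\qquad\text{for all }k.\tag{7}$$

Put $z_x=\mathbb E_{\Lambda\setminus B(x,\kappa)}\bar z_x^\circ$ and $Z=\sum z_x$. Let $W$ be the flow of $Z$, and let
$$G=K_0^W=W^*(K_0-Z/T)W.$$
Since $Z-Z^\circ\in T^{-p}\mathcal S$, the unitary $Y=\mathcal V^*W$ is the flow of an element of $T^{-p}\mathcal S$. By (5) and Lemma 4(d),
$$G\equiv\sum_xg_x.\tag{8}$$

We claim that, with $C$ independent of $k$,
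$$|G^{(k)}|_*\le(C\kappa^d)^{k+1}k!^\sigma.\tag{9}$$
Let $q_x=h_x+(v_x-z_x)/T$. Then $G^{(k)}=\sum_xW^*q_{x,k}W$, where $q_{x,k}=(\partial_s+i\operatorname{ad}_Z)^kq_x$.

Expand $q_{x,k}$ into nested commutators of local terms. A commutator with $j+1$ factors, differentiated $l_0,\dots,l_j$ times, has $\sum_i(l_i+1)=k+1$. Its norm is at most the weight $2^j\prod_iC(C\kappa)^{l_i}l_i!^\sigma$. The next step either differentiates a factor or commutes with one of $O((j+1)\kappa^d)$ overlapping terms $z_y$. It multiplies the total weight by at most
$$C\kappa\sum_i(l_i+1)^\sigma+C(j+1)\kappa^d\le C\kappa^d(k+1)^\sigma.$$
Hence $\|q_{x,k}\|\le C(C\kappa^d)^kk!^\sigma$, and $q_{x,k}$ is supported in $B(x,(2k+1)\kappa)$.

Lemma 4(b), applied to unitaries at the site $y$, gives
$$\|\Delta_{\{y\}}(W^*bW)\|\le C\|b\|(1+\operatorname{dist}(y,\operatorname{supp}b))^{-d-1}.$$
Taking $b=q_{x,k}$ and summing over $x$ proves (9).

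### Step 2. A gapped comparison Hamiltonian

Let $B=B(x_0,T^3)$ and $B'=B(x_0,2T^3)$. The operators $m_x=|g_x(-1)|+\int_{-1}^2|g_x'|\,ds$ are almost local, annihilate $\Omega$, and satisfy $m_x\ge g_x(s)$ for all $s$. Define
$$F=\sum_{x\in B'}g_x+\sum_{x\notin B'}m_x,\qquad\widehat G=\Delta_BG+\mathbb E_B\bar F.$$
By (5),
$$F\Omega=0,\qquad F\ge Q+T^{-1}\chi\mathcal N.\tag{10}$$

The operator $\widehat G$ agrees with $G$ on $B$, in the sense that
$$\widehat G-G=\mathbb E_B(\bar F-G)\text{ acts trivially on }B,\qquad|\widehat G-G|_*\le C.\tag{11}$$
It is also close to $F$ in norm:
$$\|(\widehat G-F)^{(k)}\|\le C/T\qquad(0\le k\le k_0).\tag{12}$$
To see this, write
$$\widehat G-F=\Delta_B\Big(G-\sum_xg_x\Big)+\sum_{x\notin B'}\Delta_B(g_x-m_x)+\mathbb E_B\sum_{x\in B'}(\bar g_x-g_x).$$
The first and third terms are $O(|B'|T^{-p})=O(1/T)$, by (8) and the choice of $\zeta$. The second is $O(T^{-\infty})$ by almost locality. The same bounds hold for derivatives.

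By (10) and (12), $\widehat G$ satisfies the standing hypotheses of Lemma 5. Its ground state $\widehat\Omega(s)$ is, up to a phase, within $O(1/T)$ of $\Omega$.

### Step 3. Optimal truncation

Let $\nu=\kappa^{d+1}T^{1-1/\sigma}$, so that $\nu^2\ge\kappa T$. Let $n=\lceil T^a\rceil$, so that $n\le T^{1/\sigma}$. We check the form bounds of Lemma 5(b) for $\widehat G$.

For $2\le k\le k_0$, Lemma 7, (10) and (12) give
$$\pm\widehat G^{(k)}\le\kappa\chi\mathcal N+2\le\kappa T(\widehat G+2)\le\nu^k(\widehat G+2).$$

For $k=1$, Lemma 5(a) then gives $\pm\widehat G'\le\nu(\widehat G+2)$.

For $k_0<k\le n$, we have $k!^{\sigma-1}\le T^{(1-1/\sigma)k}$. By (7) and (9),
$$\|\widehat G^{(k)}\|\le CT^{3d}(C\kappa^d)^{k+1}k!^\sigma\le CT^{3d}\kappa^d(C/\kappa)^k\,k!\,\nu^k\le k!\,\nu^k.$$
The last step uses $(C/\kappa)^k\le\kappa^{-k_0/2}\le T^{-3d-1}$. This suffices because $\widehat G+2\ge1$.

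Let $\widehat\psi$ solve $i\widehat\psi'=T\widehat G\widehat\psi$ with $\widehat\psi(-2)=\widehat\Omega(-2)$. Since $n\nu/T\le2T^{-(1/\sigma-a)/2}$, Lemma 5(b) gives
$$|\langle b\rangle_{\widehat\psi(3)}-\langle b\rangle_{\widehat\Omega(3)}|\le e^{-T^a}\|b\|\qquad\text{for all }b.\tag{13}$$

### Step 4. Identifying the end states

Call $b$ *confined to $R$* if $\|b\|\le1$ and $\operatorname{tail}_{x_0,r}(b)\le e^{-\sqrt r}$ for all $r\ge R$. By (2) and (11),
$$\|[\widehat G-G,b]\|\le e^{-T}\qquad\text{if $b$ is confined to }T^3.\tag{14}$$

Suppose $\|b\|\le1$ and $b$ is supported in $B(x_0,T^j)$, where $j\in\{1,2\}$. Conjugate $b$ by at most three unitaries. Let each be either $W(s)^{\pm1}$ or a propagator of an $(r_0,2J)$-Hamiltonian over a time at most $5T$. Then the result is confined to $T^{j+1}$. Indeed, apply (3) three times, enlarging the radius by $r/4$ each time. Each application costs at most $Cr^de^{CT-cr}$ or $Cr^de^{C\kappa^d-r/(8\kappa)}$, and both are much smaller than $e^{-\sqrt r}$.

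Let $s\in\{-2,3\}$. Then $G(s)=W^*H(s)W$ is gapped, with ground state $\Omega^W(s)=W(s)^*\Omega(s)\propto Y(s)^*\Omega$. We claim that
$$|\langle b\rangle_{\widehat\Omega(s)}-\langle b\rangle_{\Omega^W(s)}|\le Ce^{-T/8}\qquad\text{if $b=b^*$ is confined to }T^2.\tag{15}$$

At a cost $2e^{-T}$, assume $b$ is supported in $B(x_0,T^2)$. Average $e^{itG}be^{-itG}$ over a centered Gaussian $t$ of variance $T$, and apply $\mathbb E_{\Lambda\setminus B}$. Call the result $b_0$; it is self-adjoint and supported in $B$.

Times $|t|>T$ contribute $O(e^{-T/2})$. For $|t|\le T$ the evolved operator is confined to $T^3$. By (14) and Duhamel's formula, it differs from $e^{it\widehat G}be^{-it\widehat G}$ by at most $Te^{-T}$. Both $G$ and $\widehat G$ have gap at least $1/2$, so
$$\|(b_0-\langle b\rangle_\xi)\xi\|\le\delta:=Ce^{-T/8}\qquad\text{for }\xi=\widehat\Omega(s)\text{ and }\xi=\Omega^W(s).$$

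Suppose the two expectations in (15) differed by more than $4\delta$. Consider the spectral projection of $b_0$ onto the closed $2\delta$-neighborhood of the first. By Chebyshev's inequality, its expectation would be at least $3/4$ in one state and at most $1/4$ in the other.

This is impossible, because on observables supported in $B$ both states are within $O(1/T)$ of $\Omega$. For $\widehat\Omega$ this was shown in Step 2. For $\Omega^W$ it follows from $\|YcY^*-c\|\le C|B|T^{-p}\|c\|$ for $c$ supported in $B$. This proves (15).

### Step 5. Conclusion

Let $U(s',s)$ be the propagator of (1). For $s\in[-2,3]$ put
$$A_s=W(s)^*U(1,s)^*AU(1,s)W(s).$$
Each $A_s$ is confined to $T^2$, and $\partial_sA_s=-iT[G,A_s]$. By (14),
$$\Big|\frac d{ds}\langle A_s\rangle_{\widehat\psi(s)}\Big|\le Te^{-T}.$$
Outside $[0,1]$ we have $H'=V=0$, so
$$\langle A_{-2}\rangle_{\Omega^W(-2)}=\langle A\rangle_{\psi(1)},\qquad\langle A_3\rangle_{\Omega^W(3)}=\langle A\rangle_{\Omega(1)}.$$
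Combining these facts with (13), and with (15) at both ends, proves Theorem 1. ∎

## 6. Proof of Theorem 2

We switch the perturbation on, wait, and switch it off. For $\tau\in[0,1]$ set
$$\chi_\tau(s)=\varrho(3s)\,\varrho(2+3\tau/T-3s).$$
The pairs $(H_0,\chi_\tau V)$ are $2$-protocols with uniform constants. With $K=H_0+V/T$, their propagators over $[0,1]$ are
$$U_\tau=U_-e^{-i\tau K}U_+\quad\text{followed by free evolution under }H_0.$$
Here $U_\pm$ do not depend on $\tau$, and $\Phi=U_+\Omega$. The final free evolution does not change the overlap with $\Omega$ or the energy. The first assertion of Theorem 2 is (4).

Let $\delta=\max_\tau\|QU_\tau\Omega\|$. The states $U_\tau\Omega$ and $U_0\Omega$ differ by at most $4\delta$ in trace norm. Hence so do $e^{-i\tau K}\Phi$ and $\Phi$. Iterating gives
$$|\langle A\rangle_{\Phi_t}-\langle A\rangle_\Phi|\le4\delta(1+|t|)\|A\|.\tag{16}$$

Fix $t$, take $T$ large, and let $A$ be supported in $B(x_0,r)$. Put $R=C_1(T^2+|t|)$ with $C_1$ large. By (3) and Duhamel's formula, deleting all $v_x$ with $x\notin B(x_0,R)$ changes both expectations in (16) by $O(e^{-cR})$. We may therefore assume these terms are absent.

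Let $\psi_\tau$ be the final state of the protocol $(H_0,\chi_\tau V)$. The gap gives
$$\|QU_\tau\Omega\|^2=\|Q\psi_\tau\|^2\le\sum_x\big(\langle h_x\rangle_{\psi_\tau}-\langle h_x\rangle_\Omega\big).$$
For $x\notin B(x_0,2R)$, comparison with the evolution under $H_0$ and (3) bound the summand by $Ce^{-c|x-x_0|}$. To the other terms apply Theorem 1 with an exponent $a'\in(a,1/2)$. We obtain $\delta^2\le CR^de^{-T^{a'}}$. Inserting this in (16) completes the proof. ∎

## 7. Proof of Theorem 3

We build a gapped ground state that can tunnel, with amplitude $e^{-m^{1/2+o(1)}}$, into states of bounded energy in which about $m$ sites are flipped. A field of strength about $1/m$ then makes these states resonant.

We use a Rokhsar–Kivelson Hamiltonian [RK] and a canonical-path estimate [DS]. The gap comes from a one-site attractive well, a device also used by Kuwahara [K]. Notation in this section is independent of Sections 2–5.

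### 7.1 The model

Let $n$ be the least positive integer with $2^n\ge10^5n^2T$. Put $m=2^n\asymp T\log^2T$ and $w=8n^2$.

**The tree.** Draw an H-tree in $\mathbb Z^2$ with root $o=0$ and $n$ generations. At generation $j$, attach to each current endpoint two straight *wires* of length $\ell_j=w2^{\lfloor(n-j)/2\rfloor}$. They point in opposite directions, horizontally for odd $j$ and vertically for even $j$.

Since $\ell_{j+2}+\ell_{j+4}+\dots<\ell_j$, distinct branches do not meet. The lattice points on the wires form a rooted tree with $m$ leaves, and
$$\sum_{j=1}^n2^j\ell_j^2\le nw^2m.\tag{17}$$

**The measure.** A *height function* assigns $h_v\in\{0,\dots,w\}$ to each vertex and is nonincreasing away from $o$. Give the first edge of each wire the parameter $q_e=n/(n+1)$. Give every other edge of a wire of length $\ell$ the parameter $q_e=1/(\ell+1)$.

Take independent variables $\xi_e$ with $\Pr(\xi_e=j)=(1-q_e)q_e^j$ for $j\ge0$, and an independent uniform $k\in\{0,\dots,w\}$. Let $\pi$ be the law of
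$$h_v=\Big(k-\sum_{e\text{ between $o$ and }v}\xi_e\Big)_+.$$
With edges oriented away from the root,
$$\pi(h)=\frac1{w+1}\prod_{e=(u,v)}q_e^{h_u-h_v}(1-q_e)^{\mathbf 1[h_v>0]}>0.\tag{18}$$

Let $M(h)$ be the number of leaves with positive height. Along a root-to-leaf path, $\sum\xi_e$ has mean at most $n(n+1)\le w/4$. Two applications of Markov's inequality give
$$\pi(M\ge m/2\mid h_o=w)\ge1/2.\tag{19}$$

**The qubits.** Encode $h$ in qubits $\alpha=(v,i)$, $1\le i\le w$, where $\alpha$ is occupied if and only if $h_v\ge i$. Place $(v,i)$ at the site $v+(i,i)$.

The tree lies in $(w\mathbb Z\times\mathbb Z)\cup(\mathbb Z\times w\mathbb Z)$, so each site receives at most two qubits. Add unused qubits until every site of a surrounding square $\Lambda$ has two. Then $|\Lambda|=O(w^2m)$. For $d>2$, regard $\Lambda$ as a subset of a coordinate plane.

The *predecessors* of $(v,i)$ are $(v,i-1)$ and $(\mathrm{parent}(v),i)$, when they exist. Successors are defined by reversing this relation. All lie within distance $1$. Height functions correspond exactly to the configurations obeying these local constraints: every predecessor of an occupied qubit is occupied, and unused qubits are empty. Let $\mathcal K$ be the span of these configurations, and let $\Gamma$ count the violated constraints. On the full space, $M$ is the sum of the occupations of $(v,1)$ over the leaves $v$.

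**The kinetic term.** By (18), the ratio $z_\alpha=\pi(h+\mathbf 1_v)/\pi(h)$ with $h_v=i-1$ depends only on $\alpha=(v,i)$. Let $\Pi_\alpha$ project onto "all predecessors of $\alpha$ are occupied and all its successors are empty". Define
$$L=\sum_\alpha\Pi_\alpha\otimes|y_\alpha\rangle\langle y_\alpha|,\qquad y_\alpha=\frac{\sqrt{z_\alpha}\,|0\rangle-|1\rangle}{\sqrt{\max(1,z_\alpha)}},$$
where $y_\alpha$ is a vector of the qubit $\alpha$.

Each term is positive, has norm at most $2$ and commutes with $\Gamma$. The off-diagonal entries of $L$ are nonpositive. On $\mathcal K$, for real functions $f,g$, we have $\langle\sqrt\pi f,L\sqrt\pi g\rangle=\mathcal E(f,g)=\sum_v\mathcal E_v(f,g)$, where
$$\mathcal E_v(f,g)=\sum_{h'=h+\mathbf 1_v}\min(\pi(h),\pi(h'))\,(f(h')-f(h))(g(h')-g(h)).$$
The sum is over pairs of height functions. In particular $L\sqrt\pi=0$.

### 7.2 Transport from the empty configuration

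**Lemma 8.** If $f(0)=0$, then $|\mathbf E_\pi[f\mid h_o=w]|^2\le Cn^{11}m\,\mathcal E(f,f)$.

*Proof.* List the vertices $v_1=o,v_2,\dots,v_N$ in depth-first order, with parents before children. Fix $k<w$, sample $\xi$, and set
$$h^j_v=\Big(k+\mathbf 1[v\in\{v_1,\dots,v_j\}]-\sum_{e\text{ between $o$ and }v}\xi_e\Big)_+.$$
Then $h^0$ and $h^N$ have laws $\pi(\cdot\mid h_o=k)$ and $\pi(\cdot\mid h_o=k+1)$.

For $j\ge1$, the configuration $h^j$ arises from root height $k+1$ by adding $1$ to $\xi_e$ on each edge leaving $\{v_1,\dots,v_j\}$. The law of $\xi_e+1$ is at most $1/q_e$ times that of $\xi_e$. At most $n+1$ leaving edges are first edges of wires, and $(1+1/n)^{n+1}\le4$. There is at most one other leaving edge. If present, it joins $v_j$ to $v_{j+1}$ and lies on the same wire as the edge entering $v_j$.

Let $\ell(v)$ be the length of the wire containing the edge entering $v$, with $\ell(o)=1$. For $v=v_j$, the laws of both $h^{j-1}$ and $h^j$ are therefore at most $c_v\pi$, where
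$$c_v=4(w+1)(\ell(v)+1).$$
Moreover $h^j-h^{j-1}\in\{0,\mathbf 1_v\}$. Hence
$$\mathbf E|f(h^j)-f(h^{j-1})|\le(c_v\mathcal E_v(f,f))^{1/2}.$$
Sum over $j$ and $k$ and apply Cauchy–Schwarz. This bounds the left side of the lemma by $w^2(\sum_vc_v)\mathcal E(f,f)$. By (17), $\sum_vc_v\le Cnw^3m$. ∎

Let $e$ be the empty configuration. On $\mathcal K=\mathbb Ce\oplus e^\perp$ write
$$L=\begin{pmatrix}L_{00}&-b^*\\-b&L'\end{pmatrix},\qquad D=L'+100.$$
Only one move leaves $e$. Thus $0\le L_{00}\le1$ and $\|b\|\le1$, and $b\ge0$ entrywise. For large $T$ we have $100\le D\le T^2$.

The matrix $D^{-1}$ has positive entries, because $D$ is positive definite and irreducible with nonpositive off-diagonal entries. Put $u=D^{-1}b$.

**Lemma 9.** Let $S=C_2\sqrt{n^{11}m}$, with $C_2$ a large constant. There is a set $\mathcal G$ of nonzero height functions with $\pi(\mathcal G)\ge1/(36n^2)$, on which $M\ge m/2$ and $u\ge e^{-S}\sqrt\pi$.

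*Proof.* Write the positive vector $(1,u)$ as $\sqrt\pi f$. Then, entrywise,
$$(L+100)\sqrt\pi f=(L_{00}+100-\langle b,u\rangle)\,e\ge0.$$
Pairing with $\sqrt\pi/f$ gives $-\mathcal E(1/f,f)\le100$. Since $\log^2(x/y)\le(x-y)^2/(xy)$ for $x,y>0$, we obtain $\mathcal E(\log f,\log f)\le100$.

The function $g=\max(-\log f,0)$ satisfies the same bound, and $g(0)=0$ because $f(0)\ge1$. Lemma 8 and Markov's inequality give $\pi(g>S\mid h_o=w)\le1/4$. By (19), the set
$$\mathcal G=\{h_o=w,\ g\le S,\ M\ge m/2\}$$
has measure at least $1/(4(w+1))\ge1/(36n^2)$. ∎

### 7.3 A resonance

Put $\eta=\exp(-\sqrt T\log^7T)$ and $u_\lambda=(D-\lambda M-i\eta)^{-1}b$.

**Lemma 10.** For large $T$ there is $\lambda\in[0,1/T]$ with $\|u_\lambda\|=1$.

*Proof.* Suppose not. Since $\|u_0\|\le1/100$, continuity gives $\|u_\lambda\|<1$ on the whole interval. Set $X=D^{-1/2}MD^{-1/2}$ and $v=D^{-1/2}b$. We estimate the moments $\langle v,X^kv\rangle$ from both sides.

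*Upper bound.* We have $0\le X\le m/100$ and
$$v=(1-\lambda X)D^{1/2}u_\lambda-i\eta D^{-1/2}u_\lambda.$$
For $x\ge T$, taking $\lambda=1/x$ gives $\|\mathbf 1_{[x,x+\eta)}(X)v\|\le2\eta T$. At most $m/\eta$ such intervals cover the spectrum of $X$ above $T$. Hence
$$\langle v,X^kv\rangle\le T^k+4\eta T^2m^{k+1}.\tag{20}$$

*Lower bound.* The matrix $\tilde X=M^{1/2}D^{-1}M^{1/2}$ is positive semidefinite and has nonnegative entries. Moreover
$$\langle v,X^kv\rangle=\langle M^{1/2}u,\tilde X^{k-1}M^{1/2}u\rangle.$$
Let $y=\sqrt\pi\,\mathbf 1_{\mathcal G}$ and $p=\|y\|^2=\pi(\mathcal G)$. By Lemma 9, $M^{1/2}u\ge e^{-S}y$ entrywise.

Let $r=\sqrt\pi-\sqrt{\pi(0)}\,e$. Since $L\sqrt\pi=0$, we have $\langle r,Dr\rangle\le101$. By entrywise positivity and Cauchy–Schwarz,
$$\langle y,\tilde Xy\rangle\ge\frac m2\langle y,D^{-1}y\rangle\ge\frac m2\,\frac{\langle y,r\rangle^2}{\langle r,Dr\rangle}\ge\frac{mp^2}{202}\ge p\beta,$$
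where $\beta=m/(10^4n^2)\ge10T$. Jensen's inequality for the spectral measure of $\tilde X$ now gives
$$\langle v,X^kv\rangle\ge e^{-2S}p\beta^{k-1}.\tag{21}$$

Take $k=\lceil2S\rceil\asymp\sqrt T\log^{13/2}T$. The right side of (21) is at least $(p/\beta)(\beta/3)^k$, which exceeds $2T^k$ for large $T$. Comparison with (20) yields
$$\eta\ge T^{-C}(3\cdot10^4n^2)^{-k}\ge\exp\big(-C\sqrt T\log^{13/2}T\,\log\log T\big).$$
This contradicts the definition of $\eta$. ∎

### 7.4 Proof of (a)

Fix $\lambda$ as in Lemma 10 and put $\theta=\operatorname{Re}\langle b,u_\lambda\rangle\in[-1,1]$. Let $O$ project onto the qubit $(o,1)$ being empty. On $\mathcal K$ it equals $|e\rangle\langle e|$. Define
$$H_0=L+100\,\Gamma+100(1-O)+(\theta-L_{00})O,\qquad V=-\lambda TM.$$
Both are $(1,J)$-Hamiltonians with an absolute constant $J$, and both preserve $\mathcal K$. On $\mathcal K^\perp$ we have $H_0\ge98$. On $\mathcal K$,
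$$H_0=\begin{pmatrix}\theta&-b^*\\-b&D\end{pmatrix}.$$
Its lowest eigenvalue $E_0$ is at most $1$, and its second is at least $100$ by interlacing. Thus $H_0$ is gapped. Its ground state is $\Omega\propto(1,(D-E_0)^{-1}b)$, so $\|\Omega-e\|\le1/99$.

Let $K=H_0-\lambda M$, and let $\mu$ be its spectral measure in the vector $e$. Since $\operatorname{Im}\langle b,u_\lambda\rangle=\eta\|u_\lambda\|^2=\eta$, the Schur complement formula gives
$$\langle e,(K-i\eta)^{-1}e\rangle=\frac1{\theta-i\eta-\langle b,u_\lambda\rangle}=\frac1{-2i\eta}.$$
So the unimodular function $c(x)=(x+i\eta)/(x-i\eta)$ has $\mu$-mean zero, and $\iint|c(x)-c(y)|^2d\mu\,d\mu=2$. Since $|c(x)-c(y)|\le2\min(1,|x-y|/\eta)$,
$$\iint\min\big(1,(x-y)^2/\eta^2\big)\,d\mu(x)\,d\mu(y)\ge\tfrac12.$$

Now $1-|\langle e,e^{-itK}e\rangle|^2=\iint(1-\cos t(x-y))\,d\mu\,d\mu$. Average over $t\in[0,2/\eta]$ and use $1-\frac{\sin z}z\ge\frac12\min(1,z^2/4)$. The average is at least $1/4$. Hence, for some $t\le2/\eta\le t_*$,
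$$\|Oe^{-itK}e\|^2=|\langle e,e^{-itK}e\rangle|^2\le\tfrac34.$$

If $\|\Phi-\Omega\|\le1/40$, then $\|\Phi-e\|\le1/25$. Consequently
$$\langle O\rangle_\Phi-\langle O\rangle_{e^{-itK}\Phi}\ge1-\frac1{625}-\Big(\frac{\sqrt3}2+\frac1{25}\Big)^2>\frac16.\tag{22}$$

The switched state lies in $\mathcal K$, and by (4) it satisfies $\langle O\rangle_\Phi=\langle O\rangle_\Omega+O(1/T)$. For large $T$ it is therefore, up to a phase, within $1/98$ of $e$, and so within $1/40$ of $\Omega$. This holds for any fixed Gevrey ramp in place of $\varrho$. Part (a) is proved.

### 7.5 Proof of (b)

Form $\chi_\tau$ as in Section 6, using a fixed ramp of Gevrey class $\sigma$. By (16) and (22), there is $\tau\in[0,1]$ with $\|QU_\tau\Omega\|\ge\eta/72$. Put
$$\phi(s)=\lambda T\int_0^s\chi_\tau,\qquad H(s)=e^{-i\phi(s)M}H_0e^{i\phi(s)M}.$$
Since $M$ is a sum of one-site projections and $\lambda T\le1$, this is a $\sigma$-protocol with $V=0$, $r_0=1$ and $J=J(\sigma)$.

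If $\psi$ solves (1) for this protocol, then $e^{i\phi M}\psi$ evolves under $TH_0-\lambda T\chi_\tau M$. The final infidelity is therefore $\|QU_\tau\Omega\|^2\ge(\eta/72)^2$. By the gap, the final excess energy is at least this large. Hence some local term $A=h_x(1)/J$ has error at least
$$\frac{(\eta/72)^2}{J|\Lambda|}\ge\frac1{t_*}$$
for large $T$. ∎
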